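\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{null}}
\newcommand{\supp}{\operatorname{supp}}
\def\co{\colon\thinspace}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[A criterion for infinitely many closed geodesics]{A topological criterion for the existence of infinitely many closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Riemannian metric on a closed manifold with finite fundamental group and infinite second homotopy group, for instance on $\bC\bP^n$, has infinitely many closed geodesics. For a non-degenerate metric on $\bC\bP^n$, the reciprocals of the lengths of the prime closed geodesics have divergent sum. The proof rests on (1) a vanishing argument for twisted loop space homology which keeps track of length, and (2) the Smith inequality for sublevel sets which contain a closed geodesic but not its reverse.
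\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $m$. The closed geodesic problem asks whether $M$ carries infinitely many geometrically distinct closed geodesics whenever $m \geq 2$. We shall study it under the assumption that
\begin{equation}\label{eq:beta}
\parbox{30em}{there is a non-zero homomorphism $\beta \co \pi_2(M) \to \bZ/2$ which is invariant under the action of $\pi_1(M)$.}
\end{equation}
This holds, for example, if some class in $H^2(M;\bZ/2)$ is non-zero on a sphere. A closed geodesic is \emph{prime} if it is not an iterate of a shorter one, and we write $\ell(c)$ for the length of $c$.

\begin{thm}[Multiplicity Criterion]\label{thm:main}
If Condition \eqref{eq:beta} holds and $\chi(M) \neq 0$, then $M$ carries infinitely many prime closed geodesics which have a contractible iterate. If in addition all contractible closed geodesics are non-degenerate, then
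\begin{equation*}
\sum_{c \textrm{ prime}} \frac{1}{\ell(c)} = \infty .
\end{equation*}
\end{thm}

\begin{cor}\label{cor:main}
Every Riemannian metric on a closed manifold with finite fundamental group and infinite second homotopy group has infinitely many geometrically distinct closed geodesics. In particular, this is true for every Riemannian metric on $\bC\bP^n$.
\end{cor}

\begin{rem}
For a simply connected manifold, the theorems of Gromoll and Meyer \cite{GM} and of Vigu\'e-Poirrier and Sullivan \cite{VS} provide infinitely many closed geodesics unless the rational cohomology ring has a single generator. Corollary \ref{cor:main} settles the case in which that generator has degree $2$. The case of $S^2$ is due to Bangert \cite{bangert} and Franks \cite{franks}, with a growth estimate by Hingston \cite{hingston}; we obtain a proof which does not use surface dynamics. For $\bC\bP^n$ with $n \geq 2$, the conclusion was known for generic metrics by work of Rademacher \cite{rademacher}, but to our knowledge it was open even for all non-degenerate ones. (The argument for finite fundamental groups in \cite{klingenberg} is known to be incomplete.) For arbitrary metrics, Duan and Long \cite{DL} found two closed geodesics on $\bC\bP^2$, and Cieliebak, Oancea and Shelukhin \cite{COS} recently proved resonance and density results on compact rank one symmetric spaces.

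Our method says nothing about manifolds with $\pi_2 = 0$, such as spheres of dimension at least $3$, quaternionic projective spaces and the Cayley plane. It uses the reversibility of the metric, as it must, since the Katok metrics are Finsler metrics on $\bC\bP^n$ with finitely many closed geodesics \cite{ziller}.
\end{rem}

Let $\Lambda$ be the space of contractible loops in $M$, and let $\Lambda^t$ be the subspace of loops of energy at most $t^2$. The homomorphism $\beta$ defines a local system of $\bF_3$-vector spaces of rank one on $\Lambda$, with monodromy $\pm 1$ (see Section \ref{sec:cover}). We write $H_*$ for homology with these coefficients.

Our first step draws on a loose analogy with the generation criterion of Abouzaid \cite{abouzaid}. Its proof reduces an assertion about all objects of a Fukaya category to an assertion about an identity element, and the reduction takes finitely many steps. The wrapped Fukaya category of $T^*M$ is generated by a cotangent fibre, whose endomorphisms are the chains on the based loop space \cite{abouzaid-cotangent}. After twisting by $\beta$ the identity of the fibre is zero, so all the twisted invariants should vanish. Since only finitely many steps are involved, and each costs a bounded amount of length, they should vanish \emph{uniformly}. In Section \ref{sec:vanishing} we prove such a statement directly on the loop space, with no use of holomorphic curves.

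\begin{prop}\label{prop:vanishing}
There is a constant $C > 0$ such that the map $H_*(\Lambda^t) \to H_*(\Lambda^{t+C})$ is zero for every $t \geq 0$.
\end{prop}

The vanishing of $H_*(\Lambda)$ for such local systems is due to Ritter \cite{ritter} and to Albers, Frauenfelder and Oancea \cite{AFO}. The principle that vanishing symplectic homology vanishes uniformly appears in work of Ginzburg and Shon \cite{GS}.

We say that $t > 0$ is \emph{regular} if it is not the length of a contractible closed geodesic. Reversing the direction of loops defines an involution $\rho$ of $H_j(\Lambda^t)$, with eigenspaces $H_j^{\pm}(\Lambda^t)$. For regular $t$ we set
\begin{equation*}
h_j(t) = \dim H_j(\Lambda^t), \quad d(t) = \sum_j h_j(t), \quad s_j(t) = \dim H^+_j(\Lambda^t) - \dim H^-_j(\Lambda^t).
\end{equation*}
These numbers are constant on intervals of regular values. The next two results assume that
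\begin{equation}\label{eq:isolated}
\parbox{30em}{the circle of rotations of each non-constant contractible closed geodesic is isolated in the set of closed geodesics.}
\end{equation}
In that case the critical values form a discrete set. We prove the following in Section \ref{sec:symmetry}.

\begin{prop}\label{prop:symmetry}
Assume Condition \eqref{eq:isolated}. Let $I$ be a compact interval of regular values, let $d_I$ be the value of $d$ on $I$, and let $q$ be a power of $3$.
\begin{enumerate}
\item For every regular $t$, we have $\sum_j (-1)^j s_j(t) = \chi(M)$.
\item For every regular $t \in qI$, we have $d(t) \geq d_I$.
\item If $d(t) = d_I$ for every regular $t \in qI$, then each function $s_j$ is constant on the regular values in $qI$.
\end{enumerate}
\end{prop}

The idea of playing a Smith inequality such as (2) against a uniform bound such as Proposition \ref{prop:vanishing} comes from Shelukhin's work on the Hofer--Zehnder conjecture \cite{shelukhin}. It was adapted to Reeb flows on star-shaped hypersurfaces by \c{C}ineli, Ginzburg and G\"urel \cite{CGG, CGG2}. The new point is part (3), which comes from applying the Smith inequality after adding half of a critical level.

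The last ingredient is a count, which we defer to Appendix \ref{sec:counting}. In Section \ref{sec:local} we attach to each prime closed geodesic $c$ a finite weight $w(c)$, the largest dimension of the local homology of a contractible iterate of $c$. It is zero if there is no such iterate, and at most $2$ if these iterates are non-degenerate.

\begin{lem}\label{lem:counting}
Assume Condition \eqref{eq:isolated}, and that $A = \sum_c w(c)/\ell(c)$ is finite. For every compact interval $I \subset (0,\infty)$ of length $|I| > 0$, we have
\begin{equation*}
\limsup_{\lambda \to \infty} \frac{1}{\lambda} \int_{\lambda I} d(t)\, dt \leq C A\, |I|
\quad \textrm{and} \quad
\lim_{\lambda \to \infty} \sup_j \frac{1}{\lambda} \int_{\lambda I} h_j(t)\, dt = 0 .
\end{equation*}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that one of the two assertions fails. Either only finitely many prime closed geodesics have a contractible iterate, or the contractible closed geodesics are non-degenerate and $\sum 1/\ell(c)$ converges. In both cases Condition \eqref{eq:isolated} holds and $A$ is finite.

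Let $I$ be a compact interval of regular values with $|I| > 0$. By Proposition \ref{prop:symmetry}(2), the integral of $d$ over $qI$ is at least $q |I| d_I$ for every power $q$ of $3$. The first estimate in Lemma \ref{lem:counting} therefore gives $d_I \leq CA$. Every regular value lies in such an interval, so the integer-valued function $d$ is bounded.

We now choose $I$ so that $d_I$ is the maximum of $d$. The inequality in Proposition \ref{prop:symmetry}(2) is then an equality, and part (3) shows that the functions $s_j$ are constant on the regular values in $qI$. Since $\chi(M) \neq 0$, part (1) provides a degree $j$, depending on $q$, for which this constant is non-zero. It follows that $h_j \geq 1$ at every regular value in $qI$, so that
\begin{equation*}
\sup_j \frac{1}{q} \int_{qI} h_j(t)\, dt \geq |I| .
\end{equation*}
For large $q$, this contradicts the second estimate in Lemma \ref{lem:counting}.
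\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Each prime closed geodesic of $M$ is covered by finitely many prime closed geodesics of the universal cover, so we may assume that $M$ is simply connected. Then $\pi_2(M) \cong H_2(M;\bZ)$ surjects onto $\bZ$, which gives Condition \eqref{eq:beta}.

If $H^*(M;\bQ)$ needs at least two algebra generators, the rational Betti numbers of the free loop space are unbounded \cite{VS}, and this implies the existence of infinitely many closed geodesics \cite{GM}. Otherwise $H^*(M;\bQ) \cong \bQ[x]/x^{n+1}$ with $x$ of degree $2$. In that case $\chi(M) = n+1$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsubsection*{Conventions}
Chains have coefficients in $\bF_3$, and the homology of a subspace of $\Lambda$ is always twisted by $\beta$. The dimension of a graded vector space is its total dimension. When counting closed geodesics we identify those which differ by a rotation of the parameter, but we distinguish a geodesic from its reverse. This changes the counts in Theorem \ref{thm:main} by a factor of $2$.

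\section{Geometric preliminaries}

We take $\Lambda$ to consist of the contractible loops $\gamma \co \bR/\bZ \to M$ of Sobolev class $H^1$, and set
\begin{equation*}
E(\gamma) = \int_0^1 |\dot\gamma|^2, \qquad \ell(\gamma) = \sqrt{E(\gamma)}.
\end{equation*}
For a closed geodesic, $\ell$ is the length. We write $\Lambda^t = \{\ell \leq t\}$ and $\Lambda^{<t} = \{\ell < t\}$. The circle acts by rotation, and reversal is given by $\rho(\gamma)(s) = \gamma(-s)$. The iteration map $\iota_q$ sends $\gamma$ to the loop $\gamma^q(s) = \gamma(qs)$, and multiplies $\ell$ by $q$.

\subsection{A double cover of the loop space}\label{sec:cover}
By Condition \eqref{eq:beta}, the value of $\beta$ on a map $S^2 \to M$ depends neither on a base point nor on the orientation of $S^2$. Let $\tilde\Lambda$ be the space of pairs $(\gamma,u)$, where $u \co D^2 \to M$ is a disc bounding $\gamma$, and two discs are identified if $\beta$ vanishes on the sphere which they form. This is a double cover of $\Lambda$, with deck involution $\delta$. For $X \subset \Lambda$ with preimage $\tilde X$, we define
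\begin{equation*}
H_*(X) = \textrm{the $(-1)$-eigenspace of $\delta$ on } H_*(\tilde X;\bF_3).
\end{equation*}
The same definition applies to pairs and to chains. Taking an eigenspace is exact, so the usual exact sequences are available.

Rotations and reflections of the disc lift the actions of $S^1$ and $\rho$ to $\tilde\Lambda$, and the lifts commute with $\delta$. The iteration map lifts by replacing $u(z)$ with $u(z^q)$. This multiplies the class of a sphere by $q$, so the lift commutes with $\delta$ when $q$ is odd. Hence, for odd $q$, the map $\iota_q$ induces isomorphisms $H_*(X) \cong H_*(\iota_q X)$.

Constant discs trivialise the cover over the constant loops, and $\rho$ acts trivially there. For small $t > 0$ the constant loops are a deformation retract of $\Lambda^t$, so
\begin{equation}\label{eq:constants}
H_*(\Lambda^t) \cong H_*(M;\bF_3), \textrm{ with $\rho$ acting trivially.}
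\end{equation}

\subsection{Broken geodesics}\label{sec:broken}
Fix $r_0 > 0$ smaller than the injectivity radius. Let $P_N \subset \Lambda$ consist of the loops which restrict to a geodesic of length less than $r_0$ on each interval $[i/N,(i+1)/N]$. This is an open subset of $M^N$ on which $E$ is smooth. If $t^2 < N r_0^2$, then $P_N^t = P_N \cap \Lambda^t$ is compact and is a deformation retract of $\Lambda^t$, and the critical points of $E$ in $P_N^t$ are the closed geodesics in $\Lambda^t$ (see \cite[Section 16]{milnor} and \cite{klingenberg}). For regular $t$, the space $P_N^t$ is a compact manifold with boundary, so $d(t)$ is finite.

Reversal preserves $P_N$, and so does the subgroup $\bZ/q \subset S^1$ if $q$ divides $N$. The fixed points of $\bZ/q$ are the loops in $P_N$ which are $q$-fold iterates. Those which are iterates of contractible loops form the submanifold $\iota_q P_{N/q}$, which is therefore a union of components of the fixed set.

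\subsection{Local homology}\label{sec:local}
Assume Condition \eqref{eq:isolated}. The \emph{local homology} of a contractible closed geodesic $\gamma$ of length $a > 0$ is
\begin{equation*}
L_*(\gamma) = H_*(\Lambda^{<a} \cup S^1 \cdot \gamma, \Lambda^{<a}).
\end{equation*}
We write $\ind \gamma$ for the Morse index, and $\nul \gamma \leq 2m-2$ for the nullity transverse to the circle $S^1 \cdot \gamma$. We shall use the following results of Bott \cite{bott}.
\begin{enumerate}[(B1)]
\item There is a number $\Delta(\gamma) \geq 0$, the \emph{mean index}, such that $\ind \gamma^k - k \Delta(\gamma)$ is bounded. If $\Delta(\gamma) = 0$, then $\ind \gamma^k = 0$ for all $k$.
\item If $\Phi$ is the linearised Poincar\'e map of $\gamma$, then $\nul \gamma^k = \dim \ker(\Phi^k - 1)$. In particular, there is an even integer $Q$ such that $\nul \gamma^q = \nul \gamma$ whenever $q \equiv 1 \bmod Q$.
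\end{enumerate}

The next result is due to Gromoll and Meyer \cite{GM0, GM}. We recall its proof in order to explain why our coefficients make no difference.

\begin{lem}\label{lem:local}
Let $\gamma$ be a contractible closed geodesic of length $a > 0$.
\begin{enumerate}
\item If $s < a < t$ and $a$ is the only critical value of $\ell$ in $[s,t]$, then the inclusions induce isomorphisms
\begin{equation*}
H_*(\Lambda^t,\Lambda^s) \cong H_*(\Lambda^t,\Lambda^{<a}) \cong \bigoplus_{\ell(\gamma') = a} L_*(\gamma').
\end{equation*}
\item We have $L_j(\gamma) = 0$ unless $\ind \gamma \leq j \leq \ind \gamma + 2m-1$. If $\gamma$ is non-degenerate, then $\dim L_*(\gamma) \leq 2$.
\item The dimension of $L_*(\gamma^k)$ is bounded independently of $k$.
\item If $q$ is odd, and $\gamma^q$ has the same index and nullity as $\gamma$, then $\iota_q$ induces an isomorphism $L_*(\gamma) \to L_*(\gamma^q)$.
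\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the negative gradient flow and excision, for any local coefficients.

An invariant tubular neighbourhood of $S^1 \cdot \gamma$ is a bundle over a circle. Its fibre is a slice $\Sigma$, in which $\gamma$ is an isolated critical point of $E$, and over which the double cover is trivial. If $L^\Sigma_*$ denotes the local homology in the slice, the Wang sequence gives
\begin{equation*}
\dim L_j(\gamma) \leq \dim L^\Sigma_j + \dim L^\Sigma_{j-1}.
\end{equation*}
The splitting lemma of \cite{GM0} writes $E|\Sigma$ as the sum of a non-degenerate quadratic form of index $\ind \gamma$ and the restriction of $E$ to a \emph{characteristic submanifold} of dimension $\nul \gamma$. Over any field, $L^\Sigma_*$ is therefore the local homology of this restriction, shifted by $\ind \gamma$. It is finite dimensional, and is concentrated in degrees between $\ind \gamma$ and $\ind \gamma + \nul \gamma$. This proves (2).

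By (B2), there are finitely many iterates of $\gamma$ such that every $\gamma^k$ is an iterate of one of them with the same nullity. An iteration map which preserves the nullity takes a characteristic submanifold to a characteristic submanifold \cite{GM}. Up to shift, only finitely many groups $L^\Sigma_*$ occur, which proves (3).

Finally, $\iota_q$ identifies a neighbourhood of $S^1 \cdot \gamma$ with the fixed submanifold of $\bZ/q$ near $S^1 \cdot \gamma^q$, to which the gradient of $E$ is tangent. Under the hypothesis of (4), the Hessian is positive definite on the normal bundle of this submanifold. By the Morse lemma with parameters, the local pair of $\gamma^q$ deforms onto its intersection with the fixed submanifold. Since $\iota_q$ identifies the double covers, (4) follows.
\end{proof}

For a prime closed geodesic $c$, we let $w(c)$ be the supremum of $\dim L_*(c^k)$ over the contractible iterates of $c$, and $w(c) = 0$ if there are none. It is finite by part (3), applied to the first contractible iterate.

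\section{From based loops to free loops}\label{sec:vanishing}

For an open set $V \subset M$, we write $\Lambda_V^{<t}$ for the set of $\gamma \in \Lambda^{<t}$ with $\gamma(0) \in V$. These spaces play the role of the cotangent fibres. The first step expresses the vanishing of the identity in the twisted homology of the based loop space: the constant loop lies on a circle of based loops with monodromy $-1$, so its class is equal to its own negative.

\begin{lem}\label{lem:fibre}
There are a finite open cover $U_1, \ldots, U_r$ of $M$ and a constant $C_0 > 0$ such that the map
\begin{equation*}
H_*(\Lambda_V^{<t}) \to H_*(\Lambda_V^{<t+C_0})
\end{equation*}
is zero for every $t > 0$ and every open set $V$ which is contained in one of the $U_i$.
\end{lem}

\begin{proof}
Given $x_0 \in M$, choose a smooth family $\alpha_{x_0}(s)$ of loops based at $x_0$, with $s \in \bR/\bZ$, such that $\alpha_{x_0}(0)$ is constant and $\beta$ is non-zero on the sphere swept out by the family. Let $U$ be a small ball around $x_0$. Choose diffeomorphisms $\phi_x$ of $M$, depending smoothly on $x \in \overline{U}$, with $\phi_{x_0}$ the identity and $\phi_x(x_0) = x$, and put $\alpha_x(s) = \phi_x \circ \alpha_{x_0}(s)$. We cover $M$ by finitely many such balls, and let $C_0$ be an upper bound for $\ell$ on all the loops $\alpha_x(s)$.

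For loops $\alpha$ and $\gamma$ with the same base point, let $\alpha *_\theta \gamma$ be the loop which traverses $\alpha$ during $[0,\theta]$ and $\gamma$ during $[\theta,1]$. We have
\begin{equation*}
E(\alpha *_\theta \gamma) = \frac{E(\alpha)}{\theta} + \frac{E(\gamma)}{1-\theta}.
\end{equation*}
Set $\theta = C_0/(C_0+t)$. If $\ell(\alpha) \leq C_0$ and $\ell(\gamma) < t$, the right hand side is less than $(t+C_0)^2$. We may therefore define a homotopy from the inclusion $i \co \Lambda_V^{<t} \to \Lambda_V^{<t+C_0}$ to itself in three stages. First, we insert the constant loop at $\gamma(0)$ during $[0,\theta']$, with $\theta'$ increasing from $0$ to $\theta$. Next, we follow the circle $s \mapsto \alpha_{\gamma(0)}(s) *_\theta \gamma$. Finally, we undo the first stage.

A disc bounding $\gamma$ which is carried along this homotopy is modified by a sphere on which $\beta$ is non-zero. The lifted homotopy therefore connects the inclusion $\tilde\imath$ of the double covers to $\delta \circ \tilde\imath$. On the $(-1)$-eigenspace this gives $i_* = -i_*$, and hence $i_* = 0$.
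\end{proof}

It remains to assemble the free loop space from these pieces, which takes $r$ steps. Guillermou and Vichery use a similar d\'evissage for sheaves in \cite{GV}.

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
We prove by induction on $k$ that $H_*(\Lambda_V^{<t}) \to H_*(\Lambda_V^{<t+kC_0})$ vanishes for all $t > 0$ and all open sets $V \subset U_1 \cup \cdots \cup U_k$. The case $k=1$ is Lemma \ref{lem:fibre}. For $k \geq 2$, write
\begin{equation*}
V' = V \cap (U_1 \cup \cdots \cup U_{k-1}), \qquad V'' = V \cap U_k,
\end{equation*}
and consider the Mayer--Vietoris sequences
\begin{equation*}
H_j(\Lambda_{V'}^{<t}) \oplus H_j(\Lambda_{V''}^{<t}) \to H_j(\Lambda_V^{<t}) \to H_{j-1}(\Lambda_{V' \cap V''}^{<t}),
\end{equation*}
which are natural in $t$. Let $z \in H_j(\Lambda_V^{<t})$. By Lemma \ref{lem:fibre}, its boundary vanishes at level $t+C_0$. At that level, $z$ is therefore the sum of classes coming from $V'$ and $V''$. Both of them vanish at level $t + kC_0$, by the inductive hypothesis and Lemma \ref{lem:fibre} respectively.

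Taking $V = M$, and using the inclusion $\Lambda^t \subset \Lambda^{<t+1}$, we obtain the Proposition with $C = rC_0+1$.
\end{proof}

\section{Rotation and reversal}\label{sec:symmetry}

Throughout this section we assume Condition \eqref{eq:isolated}, and $q$ is a power of $3$, possibly equal to $1$.

\subsection{The Smith inequality}
We need the following twisted form of the inequality of Smith and Floyd \cite{floyd}.

\begin{lem}\label{lem:smith}
Suppose that $q$ divides $N$, and let $Y \subset P_N$ be a compact regular sublevel set of a smooth $\bZ/q$-invariant function. If $Y' = \iota_q^{-1}(Y) \subset P_{N/q}$, then
\begin{equation*}
\dim H_*(Y') \leq \dim H_*(Y).
\end{equation*}
\end{lem}

\begin{proof}
Choose a triangulation of $\tilde Y$ which is equivariant for the action of $\bZ/q \times \langle \delta \rangle$, and in which the fixed sets are subcomplexes \cite{illman}. A group of odd order acts trivially on a set with two elements, so the fixed set of a subgroup of $\bZ/q$ in $\tilde Y$ is the preimage of its fixed set in $Y$.

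Let $D$ be the $(-1)$-eigenspace of $\delta$ on the simplicial chains of $\tilde Y$, and let $D_0 \subset D$ be the subcomplex coming from the fixed set of $\bZ/3$. This group acts trivially on $D_0$, and $D/D_0$ is a bounded complex of projective $\bF_3[\bZ/3]$-modules. Hence $D$ and $D_0$ have the same Tate hypercohomology. In each degree, that of $D_0$ has dimension $\dim H_*(D_0)$. That of $D$ has dimension at most $\dim H_*(D)$, by the hypercohomology spectral sequence and the fact that a Tate cohomology group of a cyclic group is a subquotient of the coefficient module. Thus $\dim H_*(Y^{\bZ/3}) \leq \dim H_*(Y)$.

Repeating this argument for the residual actions on the successive fixed sets, we find that $\dim H_*(Y^{\bZ/q}) \leq \dim H_*(Y)$. To conclude, recall that $\iota_q Y'$ is a union of components of $Y^{\bZ/q}$, and that $H_*(\iota_q Y') \cong H_*(Y')$.
\end{proof}

\subsection{Half of a critical level}
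Let $a > 0$ be a critical value, and choose $0 < \eta < a$ so that it is the only one in $[a-\eta,a+\eta]$. Fix a multiple $N$ of $q$ with $(a+\eta)^2 < N r_0^2$, and write
\begin{equation*}
X_0 = P_N^{a-\eta}, \qquad X_1 = P_N^{a+\eta}.
\end{equation*}
The critical set $K$ at level $a$ is a finite union of circles. None of them is preserved by $\rho$: if $\gamma(-s) = \gamma(s+s_0)$ for all $s$, then $\dot\gamma(s_0/2) = 0$, which is impossible for a non-constant geodesic. We may therefore write $K = K_+ \sqcup K_-$, where $K_+$ is a union of circles and $K_- = \rho K_+$.

Choose a smooth $\bZ/q$-invariant function $\kappa_+ \geq 0$ on $P_N$ which equals $1$ near $K_+$. We take its support to be a compact subset of $\{a-\eta < \ell < a+\eta\}$ which is disjoint from the support of $\kappa_- = \kappa_+ \circ \rho$. For small $\epsilon > 0$, define
\begin{equation}\label{eq:half}
Y_+ = \{ E - \epsilon \kappa_+ + \epsilon \kappa_- \leq a^2 \}, \qquad Y_- = \rho Y_+ .
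\end{equation}

\begin{lem}\label{lem:half}
For sufficiently small $\epsilon$, the set $Y_+$ is a compact $\bZ/q$-invariant regular sublevel set with $X_0 \subset Y_+ \subset X_1$. Writing $B = H_*(Y_+,X_0)$, the inclusions induce an isomorphism
\begin{equation*}
H_*(X_1,X_0) \cong B \oplus \rho B,
\end{equation*}
whose two summands are exchanged by $\rho$.
\end{lem}

\begin{proof}
The functions $\kappa_\pm$ are locally constant near $K$, and $dE$ does not vanish on the rest of their supports. For small $\epsilon$, the four functions $E \pm \epsilon\kappa_+ \pm \epsilon\kappa_-$ therefore have the same critical points as $E$, and they all have $X_0$ and $X_1$ as their sublevel sets at $(a-\eta)^2$ and $(a+\eta)^2$. Their critical values between these two levels belong to $\{a^2 - \epsilon, a^2+\epsilon\}$. This proves the first assertion.

As the supports of $\kappa_+$ and $\kappa_-$ are disjoint, we have
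\begin{equation*}
Y_+ \cap Y_- = \{ E + \epsilon(\kappa_+ + \kappa_-) \leq a^2 \}, \quad
Y_+ \cup Y_- = \{ E - \epsilon(\kappa_+ + \kappa_-) \leq a^2 \}.
\end{equation*}
The first function has no critical value in $[(a-\eta)^2,a^2]$, and the second has none in $[a^2,(a+\eta)^2]$. Hence the inclusions $X_0 \subset Y_+ \cap Y_-$ and $Y_+ \cup Y_- \subset X_1$ are homotopy equivalences.

The complement of $\supp \kappa_\mp$ in $Y_+ \cup Y_-$ is open and is contained in $Y_\pm$. These two open sets cover $Y_+ \cup Y_-$, so excision gives
\begin{equation*}
H_*(Y_+ \cup Y_-, Y_+ \cap Y_-) \cong H_*(Y_+, Y_+ \cap Y_-) \oplus H_*(Y_-, Y_+ \cap Y_-),
\end{equation*}
which is the desired decomposition.
\end{proof}

\subsection{The trace of reversal}
For a finite dimensional $\bF_3$-vector space $W$ with an involution $\rho$, let $s(W) = \dim W^+ - \dim W^-$. This integer is additive in exact sequences. It vanishes if $W$ is the direct sum of two subspaces which are exchanged by $\rho$.

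\begin{proof}[Proof of Proposition \ref{prop:symmetry}]
(1) For small $t$, the formula follows from Equation \eqref{eq:constants}. By Lemma \ref{lem:half}, the number $s(H_j(X_1,X_0))$ is zero for every $j$. The long exact sequence of the pair shows that $\sum_j (-1)^j s_j$ does not change when $t$ crosses a critical value.

(2) Apply Lemma \ref{lem:smith} to $Y = P_N^t$, where $N$ is a large multiple of $q$. In this case $Y' = P_{N/q}^{t/q}$, and $t/q$ lies in $I$.

(3) It suffices to compare the two sides of a critical value $a$ in the interior of $qI$, and we may assume that $a \pm \eta \in qI$. By hypothesis,
\begin{equation}\label{eq:equal}
\dim H_*(X_0) = \dim H_*(X_1) = d_I .
\end{equation}
Consider the set $Y_+$ of Equation \eqref{eq:half}. Since $a/q \in I$ is regular, the set $\iota_q^{-1}(Y_+)$ is isotopic to $P_{N/q}^{a/q}$ when $\epsilon$ is small. Lemma \ref{lem:smith} implies that
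\begin{equation}\label{eq:half-smith}
\dim H_*(Y_+) \geq d_I .
\end{equation}

Let $\partial \co B \to H_{*-1}(X_0)$ be the connecting map of the pair $(Y_+,X_0)$, and write $J$ for its image and $Z$ for its kernel. The long exact sequence gives
\begin{equation*}
\dim H_*(Y_+) = d_I + \dim B - 2 \dim J,
\end{equation*}
so that Equation \eqref{eq:half-smith} reads $2 \dim J \leq \dim B$. By Lemma \ref{lem:half}, the connecting map of the pair $(X_1,X_0)$ has source $B \oplus \rho B$ and image $J + \rho J$. Therefore
\begin{equation*}
\dim H_*(X_1) = d_I + 2 \dim B - 2 \dim (J + \rho J),
\end{equation*}
and Equation \eqref{eq:equal} reads $\dim(J + \rho J) = \dim B$. Combining the two statements, we find that
\begin{equation*}
\dim (J + \rho J) \geq \dim J + \dim \rho J .
\end{equation*}
The sum $J + \rho J$ is thus direct, and the kernel of the connecting map of $(X_1,X_0)$ is $Z \oplus \rho Z$. In each degree, we obtain a $\rho$-equivariant exact sequence
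\begin{equation*}
0 \to J_j \oplus \rho J_j \to H_j(X_0) \to H_j(X_1) \to Z_j \oplus \rho Z_j \to 0 .
\end{equation*}
The invariant $s$ vanishes on the two outer terms, so $s_j(a-\eta) = s_j(a+\eta)$.
\end{proof}

\appendix

\section{Counting iterates}\label{sec:counting}

In this Appendix we prove Lemma \ref{lem:counting}, whose hypotheses remain in force. For a bounded interval $T \subset (0,\infty)$, let
\begin{equation*}
\nu_j(T) = \sum_{\ell(\gamma) \in T} \dim L_j(\gamma), \qquad \nu(T) = \sum_j \nu_j(T),
\end{equation*}
where $\gamma$ ranges over the contractible closed geodesics. We write $\nu_j^+(T)$ for the contribution to $\nu_j(T)$ of the geodesics with positive mean index.

Let $t$ be regular, and choose $t' > t+C$ so that $(t+C,t']$ contains no critical value. By Proposition \ref{prop:vanishing}, the group $H_j(\Lambda^t)$ is a quotient of $H_{j+1}(\Lambda^{t'},\Lambda^t)$. Lemma \ref{lem:local}(1) and the exact sequences of triples then give
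\begin{equation}\label{eq:window}
h_j(t) \leq \nu_{j+1}\big((t,t+C]\big).
\end{equation}

\begin{lem}\label{lem:density}
Fix $0 < b < b'$ and $C' \geq 0$, and let $T_\lambda = [\lambda b, \lambda b' + C']$. Then
\begin{equation*}
\limsup_{\lambda \to \infty} \frac{\nu(T_\lambda)}{\lambda} \leq A (b'-b)
\quad \textrm{and} \quad
\lim_{\lambda \to \infty} \sup_j \frac{\nu_j^+(T_\lambda)}{\lambda} = 0 .
\end{equation*}
\end{lem}

\begin{proof}
For a prime closed geodesic $c$, let $n_c(\lambda)$ be the number of multiples of $\ell(c)$ in $T_\lambda$. The ratio $n_c(\lambda)/\lambda$ converges to $(b'-b)/\ell(c)$, and is at most $(b'+C')/\ell(c)$ for $\lambda \geq 1$. Since $\nu(T_\lambda) \leq \sum_c w(c)\, n_c(\lambda)$ and $A$ is finite, the first estimate follows by dominated convergence.

If $c$ has positive mean index, then (B1) and Lemma \ref{lem:local}(2) show that the number of iterates of $c$ with $L_j \neq 0$ is bounded by a constant $k_c$ which does not depend on $j$. Hence
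\begin{equation*}
\sup_j \frac{\nu_j^+(T_\lambda)}{\lambda} \leq \sum_{\Delta(c) > 0} w(c) \frac{\min(n_c(\lambda),k_c)}{\lambda},
\end{equation*}
and the right hand side converges to $0$, again by dominated convergence.
\end{proof}

It remains to exclude geodesics of mean index zero. The argument follows Bangert and Klingenberg \cite{BK}, with Proposition \ref{prop:vanishing} replacing their homotopy for iterated loops.

\begin{lem}\label{lem:zero}
If $\gamma$ is a contractible closed geodesic with $\Delta(\gamma) = 0$, then $L_*(\gamma) = 0$.
\end{lem}

\begin{proof}
By (B1) and Lemma \ref{lem:local}(2), the local homology of a geodesic of mean index zero lies in degrees at most $2m-1$. Suppose that it does not always vanish, and let $e$ be the largest degree which occurs. Choose $\gamma$ with $\Delta(\gamma) = 0$ and $L_e(\gamma) \neq 0$, and let $a = \ell(\gamma)$. We represent a non-zero class in $L_e(\gamma)$ by a chain $z$ in $\Lambda^{<a} \cup S^1 \cdot \gamma$, whose boundary lies in $\Lambda^{a-\eta}$ for some $\eta > 0$.

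Let $Q$ be as in (B2), and consider an integer $q \equiv 1 \bmod Q$ with $q\eta > C$. The geodesics $\gamma$ and $\gamma^q$ both have index zero and have the same nullity. By Lemma \ref{lem:local}(4), the chain $\iota_q z$ represents a non-zero class in $L_e(\gamma^q)$. Its boundary is a cycle in $\Lambda^{q(a-\eta)}$, so by Proposition \ref{prop:vanishing} it is also the boundary of a chain $z'$ in
\begin{equation*}
\Lambda^{q(a-\eta)+C} \subset \Lambda^{<qa}.
\end{equation*}
Choose $t \in (qa,qa+1)$ so that $(qa,t]$ contains no critical value. By Lemma \ref{lem:local}(1), the cycle $\iota_q z - z'$ has non-zero image in $H_e(\Lambda^t,\Lambda^{<qa})$, and hence $h_e(t) \neq 0$. Equation \eqref{eq:window} now provides a contractible closed geodesic with $L_{e+1} \neq 0$ whose length lies in $(qa,qa+C+1]$. Its mean index is positive, by the choice of $e$.

For large $\lambda$, the number of such integers $q$ with $qa \in [\lambda,2\lambda]$ is at least a positive constant times $\lambda$. A given geodesic can arise from at most $1+(C+1)/a$ of them. It follows that $\nu_{e+1}^+([\lambda,2\lambda+C+1])/\lambda$ is bounded away from zero, which contradicts Lemma \ref{lem:density}.
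\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:counting}]
Write $I = [b,b']$. A given length lies in $(t,t+C]$ for a set of values of $t$ of measure at most $C$. Integrating Equation \eqref{eq:window}, we obtain
\begin{equation*}
\int_{\lambda I} h_j(t)\, dt \leq C\, \nu_{j+1}\big([\lambda b, \lambda b' + C]\big).
\end{equation*}
The first estimate follows by summing over $j$ and applying the first part of Lemma \ref{lem:density}. Lemma \ref{lem:zero} shows that $\nu_{j+1} = \nu_{j+1}^+$, so the second estimate follows from the second part.
\end{proof}

\end{document}
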